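\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\kw}{\mathfrak{w}}
\newcommand{\kz}{\mathfrak{z}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
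\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Todd}{Todd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title{An index theorem for higher orbital integrals on almost connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hochs, Song and Tang computed the pairings of equivariant indices with higher orbital integrals, for proper, cocompact actions by connected linear reductive Lie groups. We prove such an index theorem for every almost connected group $G$. To each element $x$ of a maximal compact subgroup we attach an explicit cyclic cocycle. These cocycles are all continuous on one convolution Banach algebra, which has the same $K$-theory as $C^*_r(G)$. They separate the points of this $K$-theory, and their pairings with the index of an elliptic operator are given by a fixed point formula. For linear reductive groups and regular $x$, the construction includes the cocycles of Song and Tang.
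\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $G$ be a Lie group with finitely many connected components, acting properly and cocompactly on a manifold $X$. The analytic assembly map \cite{BCH} assigns to a $G$-equivariant elliptic operator $D$ on $X$ a class
\begin{equation}\label{eq index class}
\ind_G(D)\in K_*(C^*_r(G)).
\end{equation}
Connes and Moscovici \cite{CM82} raised the problem of finding an intrinsic index formula for this class. One way to make the problem precise is to ask for explicit cyclic cocycles whose pairings with \eqref{eq index class} have topological expressions and determine the class completely.

Traces are not enough for this. Index formulas for the von Neumann trace were proved in \cite{CM82,Wang}, and for orbital integrals in \cite{HW18}. But for a semisimple group without discrete series, these traces vanish on $K$-theory \cite{HW19}. Song and Tang \cite{ST} introduced higher orbital integrals on Harish-Chandra's Schwartz algebra, and Hochs, Song and Tang \cite[Theorem 2.1]{HST} computed their pairings with \eqref{eq index class}. This solved the problem for \emph{connected, linear, reductive} groups. For the same groups, the formula was extended to manifolds with boundary in \cite{PPST1}. Those cocycles are defined in terms of parabolic subgroups, and the proof in \cite{HST} uses the Plancherel theorem.

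Less is known for other groups. For cocycles localised at the identity, there is an index formula on $C_c^\infty(G)$ \cite{PPT}. Piazza and Posthuma \cite{PP} extended it to the class \eqref{eq index class} when $G$ has the rapid decay property and $G/K$ is nonpositively curved, where $K<G$ is maximal compact. For discrete groups, a delocalised formula for the compactly supported index was proved in \cite{PPST2}. Nistor \cite{Nistor} compared the periodic cyclic homology of compactly supported crossed products by $G$ and by $K$ after localisation, and Gastaldi \cite{Gastaldi} recently obtained a global, stable isomorphism for almost connected Lie groups. A cocycle on compactly supported functions does not by itself pair with $K_*(C^*_r(G))$, however.

Our main result, Theorem \ref{thm index}, solves the problem for all Lie groups with finitely many components. The group need not be reductive, linear, connected or unimodular, and we assume neither rapid decay nor a curvature condition. For every $x\in K$, we define a cyclic cocycle $\Phi_x$ of degree $\dim (G/K)^x$, and prove the following.
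\begin{itemize}
\item All $\Phi_x$ are continuous on one dense Banach subalgebra of $C^*_r(G)$, whose inclusion is an isomorphism on $K$-theory.
\item The number $\langle\Phi_x,\ind_G(D)\rangle$ is given by a fixed point formula on $X^x$.
\item A class in $K_*(C^*_r(G))$ is zero if its pairings with all $\Phi_x$ are zero.
\end{itemize}
In Section \ref{sec extensions}, we show that a single cocycle $\Phi_x$ is enough if $G$ is connected. There we also recover the cocycles of \cite{ST} at regular elements, and extend the theorem to almost connected locally compact groups.

We briefly describe the proof. Connes and Moscovici \cite{CM90} and Roe \cite{Roe} associate cyclic cocycles to Alexander--Spanier cocycles; a version twisted by a group element is used in \cite{PPST2}. We apply this idea to the fundamental class of $(G/K)^x$. The main new step is a volume estimate on $G/K$, Proposition \ref{prop admissible}. It shows that the resulting cocycles grow at most exponentially, at a rate independent of $x$. Results of Kasparov \cite{Kas88}, Lafforgue \cite{Laf} and Chabert, Echterhoff and Nest \cite{CEN} imply that exponential weights do not change $K$-theory, and reduce the index formula to the case $X=G/K$. Because the cocycle has top degree on $(G/K)^x$, that case only requires the leading term in a semiclassical limit.

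\section{An index theorem}\label{sec theorem}

Let $G$ be a Lie group with finitely many connected components, and let $K<G$ be maximal compact. We write $M:=G/K$, $o:=eK$, $V:=T_oM$ and $m:=\dim M$. Fix a $G$-invariant Riemannian metric on $M$, with distance $d$ and closed balls $B(p,R)$. There is a $b>0$ such that $\vol B(p,R)\leq Ce^{bR}$ for all $p$ and $R$. Throughout, $C$ denotes a positive constant that may change from one occurrence to the next. We use the left Haar measure on $G$ that pushes forward to the Riemannian measure on $M$.

\subsection{Cocycles}

For $g\in G$, set $|g|:=d(o,go)$. For $s\geq0$, let $\cA_s(G)$ be the completion of $C_c(G)$ in the norm
\[
\|f\|_s:=\int_G e^{s|g|}|f(g)|\,dg+\sup_{g\in G}e^{s|g|}|f(g)|.
\]
This is a Banach algebra under convolution, and a dense subalgebra of $C^*_r(G)$.

Let $x\in K$, and set $l:=\dim V^x$. We write $V^\perp$ for the orthogonal complement of $V^x$ in $V$, and $\conv$ for the convex hull.

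\begin{definition}\label{def admissible}
A smooth submersion $\alpha\colon M\to\R^l$ is \emph{admissible for $x$, with exponent $a$}, if
\begin{enumerate}
\item $\alpha(o)=0$, and $\alpha(xp)=\alpha(p)$ for all $p\in M$;
\item $\alpha$ restricts to a diffeomorphism from the fixed point set $M^x$ onto $\R^l$;
\item there is a $C>0$ such that for all $R\geq1$, the set
\[
\Omega(R):=\{p\in M;\ d(p,xp)\leq R \text{ and } 0\in\conv\alpha(B(p,R))\}
\]
lies in a compact set of volume at most $Ce^{aR}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop admissible}
There is an $a>0$ such that every $x\in K$ has an admissible map with exponent $a$.
\end{proposition}

The maps we construct are linear projections in explicit coordinates on $M$; see \eqref{eq chart} and Subsection \ref{sec volume}.

For $u_0,\ldots,u_l\in\R^l$, let $\deg(u_0,\ldots,u_l)$ be the sign of $\det(u_1-u_0,\ldots,u_l-u_0)$ if $0$ is an interior point of $\conv\{u_0,\ldots,u_l\}$, and zero otherwise. For $l=0$ it is $1$. Given an admissible map $\alpha$, we define
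\begin{multline}\label{eq cocycle}
\Phi_x(f_0,\ldots,f_l):=\int_{G^{l+1}}\deg\bigl(\alpha(g_0o),\ldots,\alpha(g_lo)\bigr)\\
f_0(g_0^{-1}g_1)\cdots f_{l-1}(g_{l-1}^{-1}g_l)\,f_l(g_l^{-1}xg_0)\,dg_0\cdots dg_l.
\end{multline}
If $l=0$, this is the orbital integral $\int_Gf_0(g^{-1}xg)\,dg$.

\begin{proposition}\label{prop cocycle}
If $\alpha$ has exponent $a$ and $s>a+mb$, then $\Phi_x$ is a continuous cyclic $l$-cocycle on $\cA_s(G)$.
\end{proposition}

So one value of $s$ works for all $x\in K$.

\subsection{An index pairing}

\begin{proposition}\label{prop K}
For all $s\geq0$, the inclusion $\cA_s(G)\hookrightarrow C^*_r(G)$ induces an isomorphism on $K$-theory.
\end{proposition}

Hence $\Phi_x$ pairs with $K_j(C^*_r(G))$, where $j\in\{0,1\}$ is the parity of $l$. For an idempotent $e$ with scalar part $e_0$, and an invertible $u$ with scalar part $1$, in matrix algebras over the unitisation of $\cA_s(G)$, the pairing is \cite[III.3]{Connes}
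\begin{equation}\label{eq pairing}
\begin{split}
\langle\Phi_x,[e]-[e_0]\rangle&=\kappa_l\,(\Phi_x\#\tr)(e-e_0,\ldots,e-e_0),\\
\langle\Phi_x,[u]\rangle&=\kappa_l\,(\Phi_x\#\tr)(u^{-1}-1,u-1,\ldots,u^{-1}-1,u-1).
\end{split}
\end{equation}
We use the normalisations
\[
\kappa_{2r}=\pm(2\pi i)^r\frac{(2r)!}{r!},\qquad \kappa_{2r+1}=\pm(2\pi i)^r\,r!.
\]
The sign depends only on $l$, and absorbs the usual conventions for orientations and Chern characters. It is fixed by requiring \eqref{eq index} below to hold for the $\Spin$-Dirac operator on $X=G=\R^l$.

Let $X$ be a manifold on which $G$ acts properly and cocompactly. Let $D$ be a $G$-equivariant, symmetric, elliptic differential operator on a Hermitian $G$-vector bundle over $X$. We say that $D$ has degree $j=0$ if the bundle is graded and $D$ is odd, and degree $j=1$ if there is no grading. Then $D$ defines a class $[D]\in K_j^G(X)$, see \cite{Kas16}, and an index $\ind_G(D)\in K_j(C^*_r(G))$. Its principal symbol defines an equivariant $K$-theory class $\sigma_D$ of degree $j$ on $TX$, with compact support in the fibres.

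By Abels' theorem \cite{Abels}, there is a smooth $G$-equivariant map $q\colon X\to M$. It is proper because $X/G$ is compact. Orient $M^x$ by $\alpha$, and let $\omega_x\in H^l_c(M^x)$ be the class with integral $1$. Then $q^*\omega_x\in H^l_c(X^x)$.

For an equivariant $K$-theory class $\beta$, we write $\ch_x(\beta)$ for the cohomology class obtained by restricting $\beta$ to the fixed point set of $x$, evaluating at $x$, and applying the Chern character. Let $\cN\to X^x$ be the normal bundle, and let $\bigwedge\cN_\C$ be graded by parity. We orient each component of $TX^x$ so that the Atiyah--Segal--Singer formula \eqref{eq ASS} holds without a sign.

\begin{theorem}[Index theorem for almost connected groups]\label{thm index}
Let $G$ be a Lie group with finitely many connected components, and let $j\in\{0,1\}$. For each $x\in K$, let $\Phi_x$ be defined by any admissible map.
\begin{enumerate}
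\item[(a)] If $D$ has degree $j$, then for all $x\in K$ with $\dim V^x\equiv j \pmod 2$,
\begin{equation}\label{eq index}
\langle\Phi_x,\ind_G(D)\rangle=\int_{TX^x}q^*\omega_x\wedge\frac{\ch_x(\sigma_D)\Todd(TX^x\otimes\C)}{\ch_x(\bigwedge\cN_\C)}.
\end{equation}
\item[(b)] If $y\in K_j(C^*_r(G))$ and $\langle\Phi_x,y\rangle=0$ for all such $x$, then $y=0$.
\end{enumerate}
In particular, the right hand sides of \eqref{eq index} determine $\ind_G(D)$.
\end{theorem}

\begin{remark}
The slice $Y:=q^{-1}(o)$ is a compact $K$-manifold, and $q^*\omega_x$ is Poincar\'e dual to $Y^x\subset X^x$. So \eqref{eq index} can be written as an integral over $TX^x|_{Y^x}$, without the factor $q^*\omega_x$. No cutoff function is needed.
\end{remark}

\begin{remark}
The algebra $\cA_s(G)$ is generally not closed under holomorphic functional calculus in $C^*_r(G)$; Proposition \ref{prop K} takes the place of that property. For the groups in \cite{HST}, the cocycles can be chosen to extend to a holomorphically closed subalgebra, see Proposition \ref{prop reductive}. We do not know if this is possible for all $G$.
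\end{remark}

\section{The cocycles and their domain}\label{sec cocycles}

In this section we prove Propositions \ref{prop admissible}, \ref{prop cocycle} and \ref{prop K}. For standard facts on maximal compact subgroups, see \cite[Chapter XV]{Hochschild}.

\subsection{Coordinates on $G/K$}\label{sec coordinates}

Let $N<G$ be the largest connected, nilpotent, normal subgroup. It is closed, and $\bar G:=G/N$ has a reductive Lie algebra $\kz\oplus\ks$, with $\kz$ central and $\ks$ semisimple. The maximal compact subgroup of $N$ is normal in $G$, so it acts trivially on $M$. In this subsection and the next, we divide out this subgroup and assume that $N$ is simply connected. Then $K$ embeds into $\bar G$ as a maximal compact subgroup, and $M\to\bar G/K$ is a principal $N$-bundle.

Choose a $K$-invariant Cartan decomposition $\ks=\kk_{\ks}\oplus\kp$, and give $\ks$ the associated inner product. Let $L<\bar G$ be the stabiliser of this decomposition. Then $S:=\bar G/L$ is a symmetric space of noncompact type, possibly a point, and $(\xi,h)\mapsto\exp(\xi)h$ is a diffeomorphism $\kp\times L\to\bar G$. So $L$ has finitely many components, and $K$ is maximal compact in $L$.

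The Lie algebra $\kl=\kz\oplus\kk_{\ks}$ is of compact type. Hence $[\kl,\kl]\subset\kk$, and the quotient $L^0/K^0$ of the identity components is a vector group. Choose a $K$-invariant subspace $\kw$ of the centre of $\kl$ such that $\kl=\kk\oplus\kw$. Then $\eta\mapsto\exp(\eta)K$ is a diffeomorphism $\kw\to L/K$. Note that $K$ acts on $\kw$ through the finite group $K/K^0$.

Lift $\kp$ and $\kw$ to $K$-invariant subspaces of $\kg$. We obtain a $K$-equivariant diffeomorphism
\begin{equation}\label{eq chart}
\Psi\colon\kp\oplus\kw\oplus\kn\to M,\qquad\Psi(\xi,\eta,\zeta)=\exp(\zeta)\exp(\xi)\exp(\eta)o.
\end{equation}
We identify $\kp\oplus\kw\oplus\kn$ with $V$ via the derivative of $\Psi$ at $0$, and write $v=(v_1,v_2,v_3):=\Psi^{-1}$. We also fix a $K$-invariant decomposition $\kn=\kn_1\oplus\cdots\oplus\kn_r$, such that $\kn_i\oplus\cdots\oplus\kn_r$ is the $i$th term of the descending central series.

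\begin{lemma}\label{lem chart}
The maps $v_1$ and $v_2$ are Lipschitz, and $|v_3(p)|\leq Ce^{Cd(o,p)}$ for all $p\in M$.
\end{lemma}
\begin{proof}
The maps $v_1$ and $v_2$ factor through the projection $M\to\bar G/K$, which is equivariant and hence Lipschitz. Consider a path $h=\exp(\xi)\exp(\eta)$ in $\bar G$, and set
\[
\theta:=\frac{\sinh\ad\xi}{\ad\xi}\,\dot\xi\in\kp.
\]
The formula for the derivative of $\exp$, and the fact that $\eta$ is central in $\kl$, give
\[
h^{-1}\dot h=\Ad(\exp(-\eta))\theta+\bigl(\dot\eta-\tanh(\tfrac12\ad\xi)\theta\bigr)\in\kp\oplus\kl.
\]
The first term has norm $|\theta|$. Since $\ad\xi$ is symmetric, we have $|\dot\xi|\leq|\theta|$ and $|\tanh(\frac12\ad\xi)\theta|\leq|\theta|$. So $|\dot\xi|+|\dot\eta|$ is at most a constant times the norm of $h^{-1}\dot h$ modulo $\kk$. This proves the first claim.

For the second claim, let $R:=d(o,p)$. Write a minimising unit speed geodesic from $o$ to $p$ as $nho$, with $n=\exp(\zeta)$ and $h=\exp(\xi)\exp(\eta)$ now in $G$. By the first claim, $|\dot\xi|+|\dot\eta|\leq C$ and $|\xi|+|\eta|\leq CR$. So $\|\Ad(h)\|$ and $|h^{-1}\dot h|$ are at most $Ce^{CR}$. The vector
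\[
\Ad(h^{-1})(n^{-1}\dot n)+h^{-1}\dot h
\]
has norm $1$ modulo $\kk$, and its first term lies in $\kn$. Because $\kn\cap\kk=0$, it follows that $|n^{-1}\dot n|\leq Ce^{CR}$. Finally,
\[
\dot\zeta=\frac{\ad\zeta}{1-e^{-\ad\zeta}}(n^{-1}\dot n).
\]
The $\kn_i$-component of the right hand side is a polynomial in $n^{-1}\dot n$ and the components $\zeta_1,\ldots,\zeta_{i-1}$. Integrating, we find by induction on $i$ that $|\zeta_i|\leq Ce^{CR}$.
\end{proof}

\subsection{A volume estimate}\label{sec volume}

\begin{proof}[Proof of Proposition \ref{prop admissible}]
Let $\pr_x\colon V\to V^x\cong\R^l$ be the orthogonal projection. It is the limit of the averages of $1,x,\ldots,x^k$, so it preserves every $K$-invariant subspace. Set
\[
\alpha:=\pr_x\circ\,v.
\]
This is a submersion satisfying the first two conditions in Definition \ref{def admissible}. In the rest of the proof, constants $C$ are independent of $x$, and constants $C_x$ may depend on $x$.

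Let $R\geq1$, and let $p=\Psi(\xi,\eta,\zeta)\in\Omega(R)$. Let $v'$ be the component of $v$ in one of the summands $\kp,\kw,\kn_1,\ldots,\kn_r$, with a $K$-invariant Euclidean norm. The point $xp$ lies in $B(p,R)$, and $0$ is a convex combination of vectors $\pr_xv'(p')$ with $p'\in B(p,R)$. Therefore
\begin{equation}\label{eq oscillation}
\max\bigl\{|\pr_xv'(p)|,\ |(1-x)v'(p)|\bigr\}\leq\sup_{p'\in B(p,R)}|v'(p')-v'(p)|.
\end{equation}
In particular, $|v'(p)|$ is at most $C_x$ times the right hand side. There are only finitely many possibilities for $x|_{\kw}$, so Lemma \ref{lem chart} gives $|\eta|\leq CR$. It also gives $|\pr_x\xi|\leq CR$.

To bound $\xi-\pr_x\xi$ with a uniform coefficient of $R$, we use the symmetric space $S$. Let $\bar p\in S$ be the image of $p$, and let $A\in\Aut(\ks)$ be the action of $x$. By the polar decomposition, $d(\bar p,x^k\bar p)$ and $\log\|e^{-\ad\xi}A^ke^{\ad\xi}\|$ are bounded by fixed multiples of each other. The powers of $A$ form a bounded set in the span of the $A^i$ with $0\leq i<\dim\ks$. So each $A^k$ is a linear combination of these, with coefficients bounded by $C_x$. Since $d(\bar p,x\bar p)\leq CR$, we get
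\[
\|e^{-\ad\xi}A^ke^{\ad\xi}\|\leq C_xe^{CR}
\]
for all $k\geq0$. The inverse of the exponential map of $S$ is $1$-Lipschitz, so $|\xi-x^k\xi|\leq CR+C_x$. Averaging over $k$ gives the same bound for $|\xi-\pr_x\xi|$. We conclude that
\[
|\xi|+|\eta|\leq CR+C_x.
\]

Set $n:=\exp(\zeta)$. By the last estimate,
\[
n^{-1}B(p,R)=B(\exp(\xi)\exp(\eta)o,R)\subset B(o,CR+C_x).
\]
For $p'\in B(p,R)$, the vector $\zeta':=v_3(n^{-1}p')$ therefore satisfies $|\zeta'|\leq C_xe^{CR}$, by Lemma \ref{lem chart}. Now $v_3(p')=\log(\exp(\zeta)\exp(\zeta'))$. By the Campbell--Hausdorff formula, the $\kn_i$-component of $v_3(p')-\zeta$ is a fixed polynomial in $\zeta'$ and $\zeta_1,\ldots,\zeta_{i-1}$. So \eqref{eq oscillation} and induction on $i$ give $|\zeta|\leq C_xe^{CR}$. Hence
\[
\Omega(R)\subset\exp\bigl(\{\zeta\in\kn;\ |\zeta|\leq C_xe^{CR}\}\bigr)\cdot B(o,CR+C_x).
\]

In exponential coordinates on $N$, multiplication is polynomial and Haar measure is Lebesgue measure. By a packing argument, $\exp(\{|\zeta|\leq\rho\})$ is therefore covered by at most $C(1+\rho)^C$ left translates of a fixed compact subset of $N$. So $\Omega(R)$ is covered by at most $C_xe^{CR}$ balls of radius $CR+C_x$. Their total volume is at most $C_xe^{CR}$.
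\end{proof}

\subsection{The cocycle property}

For $\mathbf p=(p_0,\ldots,p_l)\in M^{l+1}$, we write
\[
\deg_\alpha(\mathbf p):=\deg(\alpha(p_0),\ldots,\alpha(p_l)),\qquad
\Lambda(\mathbf p):=\sum_{i=0}^{l-1}d(p_i,p_{i+1})+d(p_l,xp_0).
\]
If $\deg_\alpha(\mathbf p)\neq0$ and $\Lambda(\mathbf p)\leq R$, then $p_0\in\Omega(R)$, and all $p_i$ lie in $B(p_0,R)$. So for any admissible $\alpha$ with exponent $a$, and all $R\geq1$,
\begin{equation}\label{eq volume}
\vol\{\mathbf p;\ \deg_\alpha(\mathbf p)\neq0,\ \Lambda(\mathbf p)\leq R\}\leq Ce^{(a+mb)R}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop cocycle}]
We have
\[
|\Phi_x(f_0,\ldots,f_l)|\leq\|f_0\|_s\cdots\|f_l\|_s\int_{M^{l+1}}|\deg_\alpha(\mathbf p)|\,e^{-s\Lambda(\mathbf p)}\,d\mathbf p,
\]
and the integral is finite by \eqref{eq volume}. It remains to check the algebraic identities on $C_c(G)$.

The substitution $(g_0,\ldots,g_l)\mapsto(g_1,\ldots,g_l,xg_0)$ preserves left Haar measure. Since $\alpha$ is $x$-invariant and $\deg$ is alternating, it shows that
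\[
\Phi_x(f_l,f_0,\ldots,f_{l-1})=(-1)^l\Phi_x(f_0,\ldots,f_l).
\]
Now write out the convolutions in the Hochschild coboundary of $\Phi_x$, using cyclicity in its last term. With $u_i:=\alpha(g_io)$, its value at $(f_0,\ldots,f_{l+1})$ is
\[
-\int_{G^{l+2}}\sum_{i=0}^{l+1}(-1)^i\deg(u_0,\ldots,\widehat{u_i},\ldots,u_{l+1})\,
f_0(g_0^{-1}g_1)\cdots f_{l+1}(g_{l+1}^{-1}xg_0)\,dg_0\cdots dg_{l+1}.
\]
Each term is bounded and has compact support. If $0,u_0,\ldots,u_{l+1}$ are in general position, then the sum is the degree at $0$ of an affine map to $\R^l$, restricted to the boundary of an $(l+1)$-simplex. This is zero. General position holds almost everywhere, because $\alpha$ is a submersion.
\end{proof}

\subsection{Exponential weights and $K$-theory}

The space $M$ is a universal proper $G$-space \cite{BCH}. By \cite[Theorem 1.1]{CEN}, the assembly map
\begin{equation}\label{eq assembly}
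\mu\colon K_*^G(M)\to K_*(C^*_r(G))
\end{equation}
is an isomorphism. Proposition \ref{prop K} follows from this and from the results below. For a representation-theoretic approach to a related statement for reductive groups, see \cite{Bradd}.
\begin{enumerate}
\item Every almost connected group $G$ has a $\gamma$-element $\gamma_G\in KK_G(\C,\C)$. A homomorphism $G\to G'$ of almost connected groups with amenable kernel and closed image pulls $\gamma_{G'}$ back to $\gamma_G$ \cite[Theorems 5.7 and 5.9]{Kas88}.
\item If $G$ acts properly and isometrically on a symmetric space of noncompact type, then there is a length function $\lambda$ on $G$ such that
\begin{equation}\label{eq gamma}
\gamma_G=1\text{ in }KK^{\mathrm{ban}}_{G,t\lambda}(\C,\C)\text{ for all }t>0.
\end{equation}
See \cite[Section 2]{Laf}.
\item Suppose that \eqref{eq gamma} holds for some length function $\lambda$. Let $\cB$ be an unconditional completion of $C_c(G)$, i.e.\ a Banach algebra completion in a norm that is an increasing function of $|f|$. Then the assembly map $\mu_{\cB}\colon K_*^G(M)\to K_*(\cB)$ is an isomorphism. If $\cB$ is an involutive subalgebra of $C^*_r(G)$, then $\mu$ is the composition of $\mu_{\cB}$ with the map induced by the inclusion. See \cite[Section 1.7]{Laf} and \cite[Theorem 6.8]{GJV}.
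\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop K}]
Consider the homomorphism $G\to\Aut(\ks)$. Its image is open, and hence closed. Up to finite index, its kernel is an extension of the centre of a connected semisimple group by the radical of $G$, so it is amenable. The group $\Aut(\ks)$ acts properly and isometrically on $S$, so it satisfies \eqref{eq gamma}. Pulling back the homotopies and the length function, we see from the first result that $G$ satisfies \eqref{eq gamma} as well.

We apply the third result to $\cB:=L^1(G,e^{s|g|}dg)$. Since \eqref{eq assembly} is an isomorphism, so is $K_*(\cB)\to K_*(C^*_r(G))$. And $\cA_s(G)$ is a dense left ideal in $\cB$. Hence it is closed under holomorphic functional calculus in $\cB$, and has the same $K$-theory.
\end{proof}

\section{The index pairing on $G/K$}\label{sec GK}

We now compute the pairing of $\Phi_x$ with the indices of Dirac operators on $M$. The result is Proposition \ref{prop GK}. We identify $M$ with $V$ via \eqref{eq chart}.

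\subsection{Dirac operators}\label{sec Dirac}

A \emph{Clifford module of degree $j$} is a finite-dimensional unitary representation $U$ of $K$, with a $K$-equivariant linear map $c\colon V\to\End(U)$ such that $c(u)^*=c(u)$ and $c(u)^2=|u|^2$. If $j=0$, it also has a $K$-invariant grading operator $\epsilon$ anticommuting with $c(V)$. If $j=1$, we set $\epsilon:=1$.

Let $D_U$ be a $G$-equivariant Dirac operator on $G\times_KU\to M$ with principal symbol $c$, and let $\sigma_U\in K^j_K(V)$ be the class of this symbol at $o$. Let $\bar U$ be obtained from $U$ by changing the sign of $\epsilon$ if $j=0$, and the sign of $c$ if $j=1$. Then $[D_{\bar U}]=-[D_U]$.

There is an isomorphism $K_j^G(M)\cong K^j_K(V)$ mapping $[D_U]$ to $\sigma_U$; see \cite{Kas88} and \cite[Section 7]{CEN}. The latter group is free abelian, and is generated by the classes $\sigma_U$ \cite{EP,Karoubi}. So $K_j^G(M)$ is torsion-free, and each of its elements has the form $[D_U]$.

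\subsection{Functional calculus}

Let $\cW$ be the algebra of entire functions $\psi$ such that $z^k\psi(z)$ is bounded on every horizontal strip, for all $k\geq 0$. The Fourier transform $\hat\psi$ and all its derivatives then decay faster than any exponential. We fix a $K$-equivariant unitary trivialisation $G\times_KU\cong V\times U$ that is the identity over $o$.

\begin{lemma}\label{lem kernel}
Let $\psi\in\cW$. For $t\in(0,1]$, let $k_t$ be the Schwartz kernel of $\psi(tD_U)$. For every $A>0$, there is a $C>0$ such that for all $t$, $p$ and $p'$,
\begin{equation}\label{eq kernel bound}
\|k_t(p,p')\|\leq Ct^{-m}e^{-Ad(p,p')/t}.
\end{equation}
For all $u,u'\in V$,
\begin{equation}\label{eq kernel limit}
\lim_{t\downarrow0}t^mk_t(tu,tu')=(2\pi)^{-m}\int_Ve^{i(u-u',\xi)}\psi(c(\xi))\,d\xi.
\end{equation}
\end{lemma}
\begin{proof}
We use the finite propagation method of \cite{CGT}. Multiply the metric on $M$ by $t^{-2}$. The Dirac operator is then $D_t:=tD_U$, and the kernel of $\psi(D_t)$ is $t^mk_t$. These geometries are bounded uniformly in $t$, so elliptic and Sobolev estimates on unit balls hold with uniform constants.

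Let $\rho:=d(p,p')/t$. In the formula
\[
\psi(D_t)=\frac1{2\pi}\int_\R\hat\psi(\tau)e^{i\tau D_t}\,d\tau,
\]
only values $|\tau|\geq\rho-2$ contribute to the operator between the unit balls around $p'$ and $p$. We apply this to the functions $z^k\psi(z)$, for $k$ up to a fixed number $k_0$. It follows that $t^mk_t$ and its first derivatives at $(p,p')$, in the rescaled metric, are bounded by
\[
C\sum_{k\leq k_0}\int_{|\tau|\geq\rho-2}|\hat\psi^{(k)}(\tau)|\,d\tau\leq Ce^{-A\rho}.
\]
This proves \eqref{eq kernel bound}. It also shows that the functions $t^mk_t(tu,tu')$ are equicontinuous on compact sets.

In the coordinates $u=p/t$, the coefficients of $D_t$ converge, uniformly on compact sets, to those of the constant coefficient operator $D_0$ with symbol $c$. For $\varphi\in C_c^\infty(V,U)$,
\[
e^{i\tau D_t}\varphi-e^{i\tau D_0}\varphi=i\int_0^\tau e^{i(\tau-\tau')D_t}(D_t-D_0)e^{i\tau'D_0}\varphi\,d\tau'.
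\]
For fixed $\tau$, the sections $e^{i\tau'D_0}\varphi$ are supported in a fixed compact set. So the $L^2$-norm of the right hand side tends to zero as $t\downarrow0$. Hence $\psi(D_t)\varphi\to\psi(D_0)\varphi$ locally in $L^2$. Together with equicontinuity, this implies \eqref{eq kernel limit}.
\end{proof}

\subsection{The index on $G/K$}

For $D=tD_U$ and $j=0$, we use the idempotents from \cite{CM90},
\[
e(D):=\begin{pmatrix}e^{-D^-D^+}&e^{-D^-D^+/2}\dfrac{1-e^{-D^-D^+}}{D^-D^+}D^-\\[2mm] e^{-D^+D^-/2}D^+&1-e^{-D^+D^-}\end{pmatrix},
\qquad e_0:=\begin{pmatrix}0&0\\0&1\end{pmatrix},
\]
and set $R_i(D):=e(D)-e_0$ for all $i$. For $j=1$, we use the unitary $u(D):=-\exp(\pi i\erf(D))$. We then set $R_i(D):=u(D)^{-1}-1$ for even $i$, and $R_i(D):=u(D)-1$ for odd $i$. In both cases, the entries of $R_i(D)$ are blocks of operators $\psi(D)$ with $\psi\in\cW$. Let $k_{i,t}$ be the kernel of $R_i(tD_U)$.

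We identify the $L^2$-sections of $G\times_KU$ with $(L^2(G)\otimes U)^K$. Let $\Delta$ be the modular function of $G$, and let $C^*_r(G)$ act on $L^2(G)$ by the right regular representation, $(h\varphi)(g)=\Delta(h)^{1/2}\varphi(gh)$. Then $F\in\cA_s(G)\otimes\End(U)$ acts with kernel $(\Delta^{1/2}F)(g^{-1}g')$. Both $\Delta$ and the volumes of balls grow at most exponentially. So by \eqref{eq kernel bound}, the operators $R_i(tD_U)$ lie in $\cA_s(G)\otimes\End(U)$ for every $s$.

For every $t$, the class $[e(tD_U)]-[e_0]$, respectively $[u(tD_U)]$, is the standard representative of $\ind_G(D_U)$ in $K_j(C^*_r(G))$. By Proposition \ref{prop K}, we may use it in \eqref{eq pairing}. The factors $\Delta^{1/2}$ cancel in \eqref{eq cocycle}, because $\Delta(g_0^{-1}xg_0)=1$. So for all $t\in(0,1]$, we have $\langle\Phi_x,\ind_G(D_U)\rangle=\kappa_lI_t$, where
\begin{equation}\label{eq It}
I_t:=\int_{M^{l+1}}\deg_\alpha(\mathbf p)\tr\bigl(k_{0,t}(p_0,p_1)\cdots k_{l,t}(p_l,xp_0)\,x\bigr)\,d\mathbf p.
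\end{equation}

\begin{proposition}\label{prop GK}
Let $U$ be a Clifford module of degree $j\equiv l\pmod 2$, and orient $V^x$ by $\alpha$. Then
\begin{equation}\label{eq GK}
\langle\Phi_x,\ind_G(D_U)\rangle=\frac{\pm1}{\det(1-x|_{V^\perp})}\int_{V^x}\ch_x(\sigma_U),
\end{equation}
with a sign that depends only on $l$.
\end{proposition}
\begin{proof}
We let $t\downarrow0$ in \eqref{eq It}. By \eqref{eq kernel bound}, the integrand is bounded by
\[
Ct^{-m(l+1)}|\deg_\alpha(\mathbf p)|\,e^{-\Lambda(\mathbf p)/t}.
\]
By \eqref{eq volume}, the integral over the set where $\Lambda\geq1$ tends to zero.

Suppose that $\deg_\alpha(\mathbf p)\neq0$ and $\Lambda(\mathbf p)\leq1$. Then $p_0\in\Omega(1)$, so all $p_i$ lie in a fixed compact set. It follows that $|\alpha(p_0)|+|(1-x)v(p_0)|\leq C\Lambda(\mathbf p)$. The map $(\alpha,(1-x)v)$ vanishes only at $o$, and is an immersion at that point. Hence
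\[
|v(p_i)|\leq C\Lambda(\mathbf p)\quad\text{for all }i.
\]
After the substitution $p_i=tu_i$, the integrand on this region is therefore dominated by $C\exp(-\max_i|u_i|/C)$.

The derivative of $\alpha$ at $o$ vanishes on $V^\perp$ and is orientation preserving on $V^x$. Also, $\deg$ is invariant under linear maps with positive determinant. So $\deg_\alpha(tu_0,\ldots,tu_l)$ converges to $\deg(\pr_xu_0,\ldots,\pr_xu_l)$ almost everywhere. Let $\psi_i(\xi):=R_i(c(\xi))$, and let $k_i$ be the inverse Fourier transform of $\psi_i$. By \eqref{eq kernel limit} and dominated convergence, $I_t$ tends to
\[
I_0:=\int_{V^{l+1}}\deg(\pr_xu_0,\ldots,\pr_xu_l)\tr\bigl(k_0(u_0-u_1)\cdots k_l(u_l-xu_0)\,x\bigr)\,du_0\cdots du_l.
\]

Write $u_i=a_i+b_i\in V^x\oplus V^\perp$. The linear map
\[
(b_0,\ldots,b_l)\mapsto(b_0-b_1,\ldots,b_{l-1}-b_l,b_l-xb_0)
\]
has Jacobian $J:=\det(1-x|_{V^\perp})>0$. Integrating over the $b_i$ thus gives a factor $J^{-1}$, and replaces $k_i$ by the inverse Fourier transform $\bar k_i$ of $\psi_i|_{V^x}$. Next, we integrate over simultaneous translations of the $a_i$, using
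\begin{equation}\label{eq average}
\int_{\R^l}\deg(a_0+a,\ldots,a_l+a)\,da=\frac1{l!}\det(a_1-a_0,\ldots,a_l-a_0).
\end{equation}
Set $z_i:=a_i-a_{i+1}$, where $a_{l+1}:=a_0$. Then $z_0=-z_1-\cdots-z_l$, and the determinant in \eqref{eq average} equals $\det(z_1,\ldots,z_l)$. We find that
\[
\begin{split}
I_0&=\frac1{l!\,J}\int_{(V^x)^l}\det(z_1,\ldots,z_l)\tr\bigl(\bar k_0(z_0)\cdots\bar k_l(z_l)\,x\bigr)\,dz_1\cdots dz_l\\
&=\frac{i^l}{(2\pi)^l\,l!\,J}\int_{V^x}\tr\bigl(x\,\psi_0\,d\psi_1\wedge\cdots\wedge d\psi_l\bigr).
\end{split}
\]

If $l=2r>0$, then $\sigma_U$ is given by the idempotents $e=e(c(\xi))$ and $e_0$. By Stokes' theorem, the last integral equals
\[
\int_{V^x}\tr\bigl(x\,e\,(de)^{2r}\bigr)=\pm\, r!\,(2\pi i)^r\int_{V^x}\ch_x(\sigma_U).
\]
If $l=0$, it equals $\tr(x(e(0)-e_0))=\ch_x(\sigma_U)$. If $l=2r+1$, then $\sigma_U$ is given by $u=u(c(\xi))$, and the integral equals
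\[
(-1)^r\int_{V^x}\tr\bigl(x\,(u^{-1}du)^{2r+1}\bigr)=\pm\frac{(2r+1)!}{r!}(2\pi i)^{r+1}\int_{V^x}\ch_x(\sigma_U).
\]
All signs depend only on $l$. Multiplying by $\kappa_l$ gives \eqref{eq GK}.
\end{proof}

\section{Proof of the index theorem}\label{sec proof}

\subsection{The fixed point formula}

Let $T_x<K$ be the closure of the group generated by $x$. A compactly supported class $\beta\in K^j_{T_x}(X)$ pairs with $[D]$ to give a virtual representation of $T_x$. This is the index of the compactly supported symbol $\beta\cdot\sigma_D$; for $j=1$ it is the index of a Toeplitz operator. By the Atiyah--Segal--Singer formula \cite{ASeg,ASin}, see also \cite{Kas16}, its character at $x$ is
\begin{equation}\label{eq ASS}
\langle\beta,[D]\rangle(x)=\int_{TX^x}\ch_x(\beta)\wedge\frac{\ch_x(\sigma_D)\Todd(TX^x\otimes\C)}{\ch_x(\bigwedge\cN_\C)}.
\end{equation}
Here the orientation of a component of $TX^x$ differs from the almost complex one by a sign that depends only on $j$ and on its dimension.

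\begin{proof}[Proof of Theorem \ref{thm index}(a)]
Clifford multiplication on $\bigwedge V^\perp_\C$ defines a class in $K^0_{T_x}(V^\perp)$. The character of its restriction to $0$ has the value $\det(1-x|_{V^\perp})\neq0$ at $x$. A multiple of its product with the Bott class of $V^x$ is therefore a class $\beta\in K^j_{T_x}(M)\otimes\C$ with $\ch_x(\beta)=\omega_x$.

Define a homomorphism $\nu\colon K_j^G(M)\to\C$ by restricting the action to $T_x$ and setting
\[
\nu(z):=\langle\beta,z\rangle(x).
\]
Then $\nu(q_*[D])=\langle q^*\beta,[D]\rangle(x)$. By \eqref{eq ASS}, this is the right hand side of \eqref{eq index}. The left hand side is $\langle\Phi_x,\mu(q_*[D])\rangle$. So both sides depend only on $q_*[D]\in K_j^G(M)$. By Subsection \ref{sec Dirac}, we may assume that $X=M$ and $D=D_U$.

In that case, $\omega_x$ has top degree on $M^x$. Only the degree zero parts of $\Todd(TM^x\otimes\C)$ and $\ch_x(\bigwedge\cN_\C)$ contribute, and these are $1$ and $\det(1-x|_{V^\perp})$. So the right hand side of \eqref{eq index} equals the right hand side of \eqref{eq GK}, up to a sign depending only on $l$. By Proposition \ref{prop GK}, the equality \eqref{eq index} holds up to such a sign. This sign is $+1$ by the choice of $\kappa_l$.
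\end{proof}

\subsection{Separating $K$-theory classes}

We identify the Clifford algebra of $V$ with $\bigwedge V$ as a vector space. For $u\in V$ and homogeneous $w$,
\[
uw=u\wedge w+\iota_uw,\qquad wu=(-1)^{\deg w}(u\wedge w-\iota_uw),
\]
where $\iota$ denotes contraction. For a Clifford module $U$ and $x\in K$, set
\[
\tau_x(w):=\tr_U(\epsilon\,x\,c(w)).
\]
Let $w_x$ be the product of the elements of an oriented orthonormal basis of $V^x$.

\begin{lemma}\label{lem Clifford}
Let $U$ have degree $j$. Suppose that $\tau_x(w_x)=0$ for all $x\in K$ with $\dim V^x\equiv j\pmod2$. Then $U\cong\bar U$.
\end{lemma}
\begin{proof}
Fix any $x\in K$. We claim that $\tau_x$ vanishes on all elements of parity $j$. Let $u\in V$, and let $w$ have parity $j+1$. The trace property gives $\tau_x(wu)=(-1)^{j+1}\tau_x((x^{-1}u)w)$, that is,
\begin{equation}\label{eq twisted trace}
\tau_x\bigl((u-x^{-1}u)\wedge w\bigr)=\tau_x(\iota_{u+x^{-1}u}w).
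\end{equation}
Taking $u\in V^x$, we see that $\tau_x$ vanishes on the elements of $\bigwedge V^x$ of parity $j$ and degree less than $\dim V^x$. If $w_x$ has parity $j$, then $\tau_x(w_x)=0$ by assumption. Finally, $1-x^{-1}$ is invertible on $V^\perp$. So \eqref{eq twisted trace} expresses the value of $\tau_x$ on a monomial with a factor in $V^\perp$ by its value on an element of lower degree. The claim follows by induction on the degree.

If $j=0$, then $\tau_x$ also vanishes on odd elements, since they reverse the grading. So for both values of $j$, the operators $x\,c(w)$ and $\epsilon\,x\,c(w)$ have the same traces on $U$ as on $\bar U$. These operators span a $*$-algebra acting on $U\oplus\bar U$, and finite-dimensional modules over it are determined by their traces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm index}(b)]
Since \eqref{eq assembly} is surjective, we have $y=\ind_G(D_U)$ for some $U$. Let $x\in K$ with $l=\dim V^x\equiv j\pmod 2$.

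Every eigenspace of $x$ in $U$ is a module over the Clifford algebra of $V^x$, graded if $j=0$. There are two irreducible modules of this kind. Their symbols are the two generators of $K^j(V^x)\cong\Z$, and $\tr(\epsilon\,c(w_x))$ takes opposite, nonzero values on them. Hence $\int_{V^x}\ch_x(\sigma_U)$ is a nonzero constant times $\tau_x(w_x)$.

By Proposition \ref{prop GK}, the assumption on $y$ implies that $\tau_x(w_x)=0$ for all these $x$. Lemma \ref{lem Clifford} gives $[D_U]=[D_{\bar U}]=-[D_U]$. Because $K_j^G(M)$ is torsion-free, $[D_U]=0$, and so $y=0$.
\end{proof}

\section{Extensions and special cases}\label{sec extensions}

\subsection{Dirac induction}

Suppose that $G$ is connected. Let $\tilde K\to K$ be the double cover pulled back from $\Spin(V)$, and let $S_V$ be the $\Spin$-representation. Let $W$ be a virtual representation of $\tilde K$ on which the kernel of the covering acts by the sign character. Then $S_V\otimes W$ is a virtual Clifford module. The Connes--Kasparov isomorphism \cite{CEN} says that every class in $K_*(C^*_r(G))$ equals $\ind_G(D_{S_V\otimes W})$ for exactly one such $W$. The cocycles $\Phi_x$ invert this isomorphism explicitly.

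\begin{corollary}\label{cor induction}
Let $\tilde x\in\tilde K$ be a lift of $x\in K$, and let $e^{\pm i\theta_1},\ldots,e^{\pm i\theta_r}$ be the eigenvalues of $x$ on $V^\perp$. Then
\[
\langle\Phi_x,\ind_G(D_{S_V\otimes W})\rangle=\pm\frac{\chi_W(\tilde x)}{\prod_{k=1}^r(e^{i\theta_k/2}-e^{-i\theta_k/2})},
\]
with a sign independent of $W$. For almost every $x\in K$, the single homomorphism $\langle\Phi_x,-\rangle\colon K_*(C^*_r(G))\to\C$ is injective.
\end{corollary}
\begin{proof}
Let $\delta$ be the denominator. We have $S_V=S_{V^x}\otimes S_{V^\perp}$, and the supertrace of $\tilde x$ on $S_{V^\perp}$ is $\pm\delta$. So the integral in \eqref{eq GK} is $\pm\delta\,\chi_W(\tilde x)$, while $\det(1-x|_{V^\perp})=(-1)^r\delta^2$. This proves the formula. There are countably many nonzero $W$, and the zero set of each of their characters has measure zero, by analyticity.
\end{proof}

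\begin{example}
Let $G$ be a simply connected solvable group, or the universal cover of $\mathrm{SL}(2,\R)$. Then $K$ is trivial. Pairing with $\Phi_e$, which has degree $\dim G$, is an isomorphism from $K_*(C^*_r(G))$ onto $\Z$.
\end{example}

\subsection{Reductive groups}

Now let $G$ be connected, linear and reductive, as in \cite{HST}, and give $M$ a symmetric metric of nonpositive curvature. Let $\Xi$ be Harish-Chandra's spherical function. Let $\cL_t(G)$ be the completion of $C_c(G)$ in the norm $\sup_g(1+|g|)^t\,\Xi(g)^{-1}|f(g)|$. For large $t$, this is an algebra, closed under holomorphic functional calculus in $C^*_r(G)$ \cite[Section 4]{Laf}. The orbital integral of $x$ is continuous on it for large $t$ \cite{HC,PPST1}, and so are the cocycles of \cite{ST}. It contains Harish-Chandra's Schwartz algebra $\cC(G)$, and $\cA_s(G)$ for large $s$. So a cocycle on $\cL_t(G)$ defines the same pairing via each of these algebras.

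Let $P=M_PA_PN_P$ be a maximal cuspidal parabolic subgroup, and let $T<K\cap M_P$ be a maximal torus. Let $H(g)\in\ka$ be the logarithm of the $A_P$-component of $g\in KM_PA_PN_P$. We call $x\in T$ regular if $\kg^x=\kt\oplus\ka$. For $l=\dim\ka$, the cocycle of Song and Tang is
\begin{multline}\label{eq ST}
\Phi^P_x(f_0,\ldots,f_l)=\int_{M_P/Z_{M_P}(x)}\int_K\int_{N_P}\int_{G^l}\det\bigl(H(y_1\cdots y_lk),\ldots,H(y_lk)\bigr)\\
f_0\bigl(khxh^{-1}nk^{-1}(y_1\cdots y_l)^{-1}\bigr)f_1(y_1)\cdots f_l(y_l)\,dy\,dn\,dk\,dh.
\end{multline}
We write $\pr\colon M\to M^x$ for the nearest point projection, and $\log_p$ for the inverse of the Riemannian exponential map at $p$.

\begin{proposition}\label{prop reductive}
\begin{enumerate}
\item[(a)] For all $x\in K$, the map $\alpha=\log_o\circ\pr$ is admissible. The corresponding cocycle $\Phi_x$ extends continuously to $\cL_t(G)$ for large $t$, and hence to $\cC(G)$.
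\item[(b)] For regular $x\in T$, the map $\alpha(go)=H(g^{-1})$ is admissible. The corresponding cocycle $\Phi_x$ is a positive multiple of $\Phi^P_x$.
\end{enumerate}
\end{proposition}
\begin{proof}
Both maps are $x$-invariant Lipschitz submersions. In case (b), this is because $P$ acts transitively on $M$, and $\alpha(gp)=\alpha(p)-H(g)$ for $g\in P$. On $M^x$, which is $A_Po$ in case (b), both maps equal $\pm\log_o$. Comparison with the tangent space at $\pr(p)$ gives $d(p,\pr(p))\leq Cd(p,xp)$. So for $p\in\Omega(R)$, both $d(p,\pr(p))$ and $|\alpha(\pr(p))|$ are at most $CR$. Hence $\Omega(R)\subset B(o,CR)$, and both maps are admissible.

(a) Let $q_0,\ldots,q_l\in M^x$ form a set of diameter $\rho$, and consider
\[
\Sigma:=\{p\in M^x;\ 0\in\conv\{\log_pq_0,\ldots,\log_pq_l\}\}.
\]
This is the image of the standard simplex under the map sending $(t_0,\ldots,t_l)$ to the point where $\frac12\sum_it_id(-,q_i)^2$ is minimal. That point lies within distance $\rho$ of every $q_i$, and the Hessian of the function is at least $1$. So the derivative of the map is bounded by $C\rho$, and $\vol\Sigma\leq C\rho^l$.

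The centraliser $Z$ of $x$ is unimodular, acts transitively on $M^x$ with compact stabilisers, and commutes with $\pr$. Take $q_i=\pr(p_i)$. If $z\in Z$ and $\deg_\alpha(z\mathbf p)\neq0$, then $z^{-1}o\in\Sigma$. Hence
\[
\int_Z|\deg_\alpha(z\mathbf p)|\,dz\leq C\Lambda(\mathbf p)^l.
\]
The product of the $f_i$ in \eqref{eq cocycle} is invariant under the diagonal action of $Z$. With $f_i'(g):=(1+|g|)^l|f_i(g)|$, we obtain
\[
|\Phi_x(f_0,\ldots,f_l)|\leq C\int_{Z\backslash G}(f_0'*\cdots*f_l')(g^{-1}xg)\,d(Zg).
\]
The claim follows from continuity of convolution and of the orbital integral on $\cL_{t-l}(G)$.

(b) In \eqref{eq cocycle}, substitute $g_0=g^{-1}$ and $g_i=x(y_i\cdots y_lg)^{-1}$ for $i\geq1$. The integrand becomes
\[
\deg\bigl(H(g),H(y_1\cdots y_lg),\ldots,H(y_lg)\bigr)f_0\bigl(gxg^{-1}(y_1\cdots y_l)^{-1}\bigr)f_1(y_1)\cdots f_l(y_l).
\]
Write $g=khna\in KM_PN_PA_P$. In this order, $dg$ is a constant multiple of $dk\,dh\,dn\,da$. We have $H(yg)=H(yk)+\log a$ for all $y\in G$, and $gxg^{-1}=khnxn^{-1}h^{-1}k^{-1}$. By \eqref{eq average}, integrating over $a$ gives $1/l!$ times the determinant in \eqref{eq ST}.

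Since $x$ is regular, $n\mapsto x^{-1}nxn^{-1}$ is a diffeomorphism of $N_P$ with constant Jacobian, and $Z_{M_P}(x)$ is compact. Conjugation by $h$ preserves $dn$. So the remaining integral is a positive multiple of \eqref{eq ST}.
\end{proof}

For regular $x$, Theorem \ref{thm index} therefore computes the pairing in \cite[Theorem 2.1]{HST}. It does so in terms of $X^x$ rather than a quotient of $X$; compare \cite[Remark 2.4]{HST}. For singular $x$, the cocycles $\Phi_x$ and $\Phi_x^P$ are different in general.

\subsection{Locally compact groups}

Let $G$ be a second countable, locally compact group such that $G/G^0$ is compact. Then $G$ has a compact normal subgroup $K_1<K$ for which $G/K_1$ is a Lie group with finitely many components. Since $M=(G/K_1)/(K/K_1)$, Proposition \ref{prop admissible} provides admissible maps for all $x\in K$.

The definition \eqref{eq cocycle} and the proof of Proposition \ref{prop cocycle} only use Haar measure and the action on $M$. The results quoted from \cite{CEN,EP,Kas88,Laf} hold for such groups, and $K$ acts on each Clifford module through a Lie quotient. So Theorem \ref{thm index} holds for $G$, with the same proof, for operators on manifolds and bundles on which $G$ acts smoothly through a Lie quotient.

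\section{Notation}

\begin{itemize}
\item Groups: $G$, $K$ (Section \ref{sec theorem}); $N$, $\bar G$, $L$ (Section \ref{sec cocycles}); $T_x$ (Section \ref{sec proof}).
\item Spaces: $M$, $V$, $V^\perp$, $X$, $\Omega(R)$ (Section \ref{sec theorem}); $S$ (Section \ref{sec cocycles}).
\item Maps: $\alpha$, $\deg$, $q$ (Section \ref{sec theorem}); $\Psi$, $v$, $\pr_x$, $\deg_\alpha$, $\Lambda$ (Section \ref{sec cocycles}).
\item Algebras and cocycles: $\cA_s(G)$, $\Phi_x$ (Section \ref{sec theorem}); $\cL_t(G)$, $\Phi^P_x$ (Section \ref{sec extensions}).
\item Operators and classes: $D$, $\sigma_D$, $\omega_x$, $\ch_x$ (Section \ref{sec theorem}); $D_U$, $\sigma_U$ (Section \ref{sec GK}).
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Abels} H.~Abels. Parallelizability of proper actions, global $K$-slices and maximal compact subgroups. \emph{Math. Ann.} 212 (1974), 1--19.

\bibitem{ASeg} M.~F. Atiyah and G.~B. Segal. The index of elliptic operators II. \emph{Ann. of Math.} 87 (1968), 531--545.

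\bibitem{ASin} M.~F. Atiyah and I.~M. Singer. The index of elliptic operators I, III. \emph{Ann. of Math.} 87 (1968), 484--530, 546--604.

\bibitem{BCH} P.~Baum, A.~Connes and N.~Higson. Classifying space for proper actions and $K$-theory of group $C^*$-algebras. \emph{Contemp. Math.} 167 (1994), 240--291.

\bibitem{Bradd} J.~Bradd. Compatible decomposition of the Casselman algebra and the reduced group $C^*$-algebra of a real reductive group. arXiv:2312.11773.

\bibitem{CEN} J.~Chabert, S.~Echterhoff and R.~Nest. The Connes--Kasparov conjecture for almost connected groups and for linear $p$-adic groups. \emph{Publ. Math. IH\'ES} 97 (2003), 239--278.

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor. Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. \emph{J. Differential Geom.} 17 (1982), 15--53.

\bibitem{Connes} A.~Connes. \emph{Noncommutative geometry}. Academic Press, 1994.

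\bibitem{CM82} A.~Connes and H.~Moscovici. The $L^2$-index theorem for homogeneous spaces of Lie groups. \emph{Ann. of Math.} 115 (1982), 291--330.

\bibitem{CM90} A.~Connes and H.~Moscovici. Cyclic cohomology, the Novikov conjecture and hyperbolic groups. \emph{Topology} 29 (1990), 345--388.

\bibitem{EP} S.~Echterhoff and O.~Pfante. Equivariant $K$-theory of finite dimensional real vector spaces. \emph{M\"unster J. Math.} 2 (2009). arXiv:0903.1035.

\bibitem{Gastaldi} A.~Gastaldi. Periodic cyclic homology of smooth crossed product algebras. arXiv:2612.14944.

\bibitem{GJV} M.~P. Gomez Aparicio, P.~Julg and A.~Valette. The Baum--Connes conjecture: an extended survey. In \emph{Advances in noncommutative geometry}, Springer, 2019. arXiv:1905.10081.

\bibitem{HC} Harish-Chandra. Discrete series for semisimple Lie groups II. \emph{Acta Math.} 116 (1966), 1--111.

\bibitem{HST} P.~Hochs, Y.~Song and X.~Tang. An index theorem for higher orbital integrals. \emph{Math. Ann.} 382 (2022). arXiv:2005.06119.

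\bibitem{HW18} P.~Hochs and H.~Wang. A fixed point formula and Harish-Chandra's character formula. \emph{Proc. Lond. Math. Soc.} 116 (2018), 1--32.

\bibitem{HW19} P.~Hochs and H.~Wang. Orbital integrals and $K$-theory classes. \emph{Ann. K-Theory} 4 (2019), 185--209.

\bibitem{Hochschild} G.~Hochschild. \emph{The structure of Lie groups}. Holden-Day, 1965.

\bibitem{Karoubi} M.~Karoubi. Equivariant $K$-theory of real vector spaces and real projective spaces. \emph{Topology Appl.} 122 (2002), 531--546.

\bibitem{Kas88} G.~Kasparov. Equivariant $KK$-theory and the Novikov conjecture. \emph{Invent. Math.} 91 (1988), 147--201.

\bibitem{Kas16} G.~Kasparov. Elliptic and transversally elliptic index theory from the viewpoint of $KK$-theory. \emph{J. Noncommut. Geom.} 10 (2016), 1303--1378.

\bibitem{Laf} V.~Lafforgue. $K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes. \emph{Invent. Math.} 149 (2002), 1--95.

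\bibitem{Nistor} V.~Nistor. Cyclic cohomology of crossed products by algebraic groups. \emph{Invent. Math.} 112 (1993), 615--638.

\bibitem{PPT} M.~Pflaum, H.~Posthuma and X.~Tang. The transverse index theorem for proper cocompact actions of Lie groupoids. \emph{J. Differential Geom.} 99 (2015), 443--472.

\bibitem{PP} P.~Piazza and H.~Posthuma. Higher genera for proper actions of Lie groups. \emph{Ann. K-Theory} 4 (2019). arXiv:1801.06676.

\bibitem{PPST1} P.~Piazza, H.~Posthuma, Y.~Song and X.~Tang. Higher orbital integrals, rho numbers and index theory. arXiv:2108.00982.

\bibitem{PPST2} P.~Piazza, H.~Posthuma, Y.~Song and X.~Tang. Higher Lefschetz formulas on $\Gamma$-proper manifolds. arXiv:2512.14318.

\bibitem{Roe} J.~Roe. Coarse cohomology and index theory on complete Riemannian manifolds. \emph{Mem. Amer. Math. Soc.} 104 (1993), no.~497.

\bibitem{ST} Y.~Song and X.~Tang. Higher orbit integrals, cyclic cocycles, and $K$-theory of reduced group $C^*$-algebra. arXiv:1910.00175.

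\bibitem{Wang} H.~Wang. $L^2$-index formula for proper cocompact group actions. \emph{J. Noncommut. Geom.} 8 (2014), 393--432.

\end{thebibliography}

\end{document}
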